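# PHASE COEXISTENCE FOR NONREVERSIBLE STOCHASTIC REACTION-DIFFUSION EQUATIONS

Claude

*Autonomous unpublished manuscript*

On a bounded domain, small noise large deviations show that the two wells of a bistable stochastic reaction-diffusion equation are metastable. We prove that on $\mathbb R^d$, $d\ge2$, they can be stable for all time. For small additive isotropic noise with a regularized Riesz covariance, there is a value of the external field at which the equation has two invariant measures, one concentrated near each well. The dynamics is not reversible, the reaction term need not be symmetric, and droplets shrink only by curvature. The proof shows that, at fixed noise strength, the interface follows a linear stochastic heat equation on all large scales.

*AMS 2020 subject classifications.* Primary 60H15; secondary 37L55, 82C26, 82C28.

*Key words and phrases.* Stochastic Allen–Cahn equation, invariant measures, phase transition, small noise asymptotics, renormalization.

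**1. Introduction.** The small noise theory of Freidlin and Wentzell [12] extends to a large class of stochastic partial differential equations. Budhiraja, Dupuis and Maroulas [8] proved a uniform large deviation principle for reaction-diffusion equations on bounded domains, and they point to exit times and invariant measures as the reason for wanting uniformity. For invariant measures on bounded domains see [9, 23]. When the noise is nondegenerate, one typically finds a single invariant measure, and each well is left after an exponentially long time.

This paper concerns the same long time question on the whole space, for the equation

$$du=(\Delta u+f(u)+h)\,dt+\varepsilon\,dW,\qquad z\in\mathbb R^d. \tag{1.1}$$

Here $f$ is bistable, $h$ is a constant, and $W$ is a Wiener process with a homogeneous and isotropic spatial covariance. Droplets of the opposite phase, of every size, now appear at positive density. The question is whether the two wells nevertheless carry different invariant measures. A large deviation principle on bounded sets cannot decide this, because $\varepsilon$ is fixed while the droplet size tends to infinity.

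Existence of an invariant measure on $\mathbb R^d$ is proved in [1, 2], and ergodicity under contractivity or weak noise conditions is studied in [17, 22]. Several invariant measures are known to occur when the noise vanishes at an equilibrium [18]. They also occur for space-time white noise, where the dynamics is reversible and one can study Gibbs measures [5, 15]. For colored noise no formula for the invariant measures is available.

The standard tool for nonreversible dynamics is Toom's theorem [25] and its variants [6, 24]. It requires droplets to be eroded at a speed bounded below. In an isotropic equation this cannot hold for both phases, and the physical prediction is that the phases coexist where the speed of a planar front vanishes [4, 19, 20]. At that point a droplet of radius $R$ should shrink at speed of order $1/R$. The corrections to the speed caused by the noise are not explicit and do not decay with $R$, so they must cancel to a precision better than $1/R$ for every $R$. Sharp interface limits such as [13, 26] send the noise to zero with the interface width and do not address this.

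Theorem 1 below proves coexistence when the covariance decays like $|z|^{-a}$, $0<a<\min\{2,d-1\}$. To our knowledge it is the first such result for a nonreversible equation of the form (1.1). Rapidly decaying covariances are not covered; see Section 7.

The proof is an induction on scales with three parts. Erosion by curvature makes large defects of the pure phases rare. A boundary regularity argument keeps the interface thin. A renormalization step then improves the approximation of the interface by a linear equation. As in [8], controlled versions of the equation are the basic tool. The treatment of sparse defects goes back to [6, 14], the improvement of flatness to [3, 21], and the strategy of contracting toward a Gaussian model to [7].

Section 2 contains the assumptions and two lemmas. Section 3 states the main theorem and reduces it to four others. Sections 4, 5 and 6 carry out the three parts of the induction. Section 7 discusses other models, and an Appendix contains the Gaussian estimates and the first step of the induction.

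We write $z=(x,y)\in\mathbb R^{d-1}\times\mathbb R$, and a *frame* is an orthonormal coordinate system of this form. The Hölder seminorm of a function on $\mathbb R^{d-1}$ is $[\psi]_\beta$, and $\|\cdot\|_2$ is the norm of $L^2(\mathbb P)$. A *cell* is a unit cube of a fixed space-time lattice. Every statement about one phase includes its mirror image for the other.

**2. Preliminaries.**

ASSUMPTION 1. The function $f$ is a polynomial of odd degree with exactly three real zeros $u_-<u_0<u_+$. Moreover $f'<0$ on $(-\infty,u_-]\cup[u_+,\infty)$, and $\int_{u_-}^{u_+}f=0$.

ASSUMPTION 2. We have $d\ge2$ and $0<a<\min\{2,d-1\}$. The centered Gaussian field $W$ has covariance $(t\wedge t')Q(z-z')$. The function $Q\in C^6$ is radial and, for some $p$,

$$|\nabla^jQ(z)|\le C_j|z|^{-a-j}\quad(|z|\ge1,\ j\ge0),\qquad \hat Q(\xi)\ge c|\xi|^{a-d}(1+|\xi|)^{-p}.$$

An example is $f(u)=u-u^3$ with $\hat Q(\xi)=|\xi|^{a-d}(1+|\xi|^2)^{-5}$.

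Let $U$ be an increasing solution of $U''+f(U)=0$ with $U(\pm\infty)=u_\pm$. Put $\Lambda=\sup f'$, and fix $c_0>0$ with $f'\le-c_0$ outside $(u_-+c_0,u_+-c_0)$. Set

$$s=1-a/2\in(0,1),\qquad \omega_L=\varepsilon L^s .$$

A *solution* on a space-time domain is a function $u$ such that $u-\varepsilon W$ solves the resulting parabolic equation. A solution with *control* $\varphi$ has $h+\varphi$ in place of $h$. Global solutions of polynomial growth exist and are unique.

We use two standard consequences of the maximum principle. First, if the increments of $\varepsilon W$ are bounded by $R$ in $C^2$ on $[t-1,t]\times B(z,1)$, then every solution there satisfies

$$|u(t,z)|\le C(1+R). \tag{2.1}$$

Second, during a time $T$ the effect of boundary values at distance $\rho$ is damped by $e^{CT-c\rho}$. We call this *finite speed*.

LEMMA 1. *Let $\eta$ be small. Let $u,u'$ be solutions on $[t_0,t_1]\times O$, where $O$ is bounded and the control of $u'$ exceeds that of $u$ by at least $\eta^{1/2}$. If $u\le u'+2\eta$ on the parabolic boundary, then $u\le u'$ at times $t\ge t_0+1$ and at distance at least $1$ from $\partial O$.*

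PROOF. Where $F=u-u'$ is positive, $\partial_tF\le\Delta F+\Lambda F-\eta^{1/2}$. Hence $F\le2\eta$. Now compare $F$ on $B(z_0,1)$ with $2\eta(t_0+1-t)_++2\eta|z-z_0|^2$. □

For $D\in[1/2,2]$ let $S_t=e^{tD\Delta_x}$, and define

$$Z_{t,t'}(x,y)=\varepsilon\int_t^{t'}S_{t'-r}W(dr,\cdot,y)(x).$$

Let $Y$ be a square integrable functional of the noise in $I\times B(z,\rho)$. Its *response* $\mathsf RY\in L^2(I)$ is defined by

$$\int_I \mathsf RY\,\phi\,dt=\frac d{d\delta}\Big|_{\delta=0}\mathbb E\,Y\Big(W+\delta\int_0^\cdot\phi\,dt\Big),\qquad\phi\in L^2(I).$$

Fix $a'$ with $a<a'<\min\{2a,a+1,d-1,2\}$.

LEMMA 2. *There are $q$ and $\kappa_0>0$ for which the following hold.*

1. *An adapted control of Cameron–Martin norm at most $\delta\le1$ changes the law of the noise by at most $C\delta$ in total variation. It raises a probability $\pi$ to at most $C\sqrt\pi$. For $L\ge1$, the control $\omega_LL^{-2}\phi(t/L^2,z/L)$ has norm at most $C\|\phi\|_{L^2_tH^q_z}$.*

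2. *Let $Y,Y'$ depend on the noise in $I\times B(z,\rho)$ and $I\times B(z',\rho)$, where $\rho\ge1$ and $|z-z'|\ge C\rho$. Then $\|\mathsf RY\|\le C\rho^{a/2}\|Y\|_2$ and*
$$\operatorname{Cov}(Y,Y')=Q(z-z')\langle\mathsf RY,\mathsf RY'\rangle+O\big(\|Y\|_2\|Y'\|_2(\rho/|z-z'|)^{a'}\big).$$

3. *Consider $n$ events of probability at most $\pi$, each depending on the noise in a cylinder of radius $\rho\ge1$. Suppose any two cylinders are disjoint in time or at distance at least $C_n\rho$. Then the events occur together with probability at most $\pi^{n/2}$.*

4. *The variances of $Z_{0,t}$ and $\partial_DZ_{0,t}$ are at most $C\varepsilon^2t^s$. Increments in $x$ and in $t$ have variances at most $C\varepsilon^2|x-x'|^{2s}$ and $C\varepsilon^2|t-t'|^s$. A rigid motion of the plane of integration that displaces its points within $\sqrt t$ of $x$ by at most $\delta$ changes $Z_{0,t}$ by a variable of variance at most $C\varepsilon^2\delta^{\kappa_0}t^{s-\kappa_0/2}$.*

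The proof is in the Appendix.

**3. The coexistence theorem.**

3.1. *The main result.*

THEOREM 1. *Suppose Assumptions 1 and 2 hold. For every sufficiently small $\varepsilon>0$ there is $h_c(\varepsilon)\in[-\varepsilon,\varepsilon]$ such that (1.1) with $h=h_c(\varepsilon)$ has two invariant probability measures $\nu^-_\varepsilon\ne\nu^+_\varepsilon$. They are invariant under Euclidean motions, and*

$$\lim_{\varepsilon\to0}\nu^\pm_\varepsilon\{|u(0)-u_\pm|>\sqrt\varepsilon\}=0 .$$

*If $f$ is odd, one can take $h_c(\varepsilon)=0$.*

3.2. *Scales and levels.* Choose constants $1\gg\alpha\gg\theta\gg\gamma>0$ in this order, and put $\beta=s+2\gamma$. To a length $L$ we attach

$$\omega=\omega_L,\qquad\lambda=L^{-\alpha},\qquad K=L^\theta,\qquad A=L^\gamma,\qquad N_L=\varepsilon L^{-\gamma}.$$

The powers $A^C$ that occur will be much smaller than $K^c$, and the powers $K^C$ much smaller than $\lambda^{-c}$. A height is *negligible* if it is $O(\lambda^{10}\omega)$. A function is *$L$-admissible* if $[\psi]_\beta\le N_L$.

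By Dudley's bound and Gaussian concentration, the standard deviations in Lemma 2(4), multiplied by $A^{1/100}$, bound the corresponding variables uniformly over any region of size polynomial in $L$. This holds up to negligible errors and outside an event of probability $\exp(-L^c)$. We call this the *Gaussian event*.

Let $L_0=\varepsilon^{-1/1000}$ and $L_{j+1}=L_j^{1+\theta}$. Let $B_0=2000/s$, and let $B\gg B_0$ be a power of $1+\theta$. Put

$$\ell_k=L_0^{B^k},\qquad r_k=\ell_k^{B_0},\qquad n=\lceil4B\rceil+1.$$

Choose $M'\gg B$, then $M\gg BM'$, and finally $\varepsilon$ small. With $r=\ell_0^{s/10}$ and $\zeta=\varepsilon r$, define

$$(\tau_0,b_0,w_0,\eta_0)=(r,\ r^3,\ \varepsilon r^4,\ e^{-\sqrt r}),$$
$$(\tau_{k+1},b_{k+1},w_{k+1},\eta_{k+1})=(r_k^6,\ 3r_k^{12},\ 30r_k^{12},\ e^{-r_k^3}).$$

Then $\tau_k^2\le b_k\le\ell_k^{1/2}$ and $\varepsilon b_k^\beta\le w_k\le\varepsilon\ell_k^{s/2}$. In particular $w_k$ is negligible at every scale $L\ge\ell_k$. We drop the index $k$ when it is clear.

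DEFINITION 1. Let $u$ be a function on $\mathbb R^d$, $z=(x,y)$ and $c\in[-\infty,\infty]$.

At level $0$, write $u\prec c$ at $z$ if $u(z)\le\bar U(c-y)+\zeta$. Here $\bar U$ equals $u_-$ on $[-\infty,-b_0)$, equals $U$ on $[-b_0,b_0]$, and equals $+\infty$ on $(b_0,\infty]$. Call $u$ *$0$-minus* at $z$ if $u(z)\le u_-+\zeta$.

Call $u$ *$(k+1)$-minus* at $z$ if it is $k$-minus on $B(z,r_k^{12})$ outside $n$ balls of radius $r_k\log r_k$. At a level $k\ge1$, write $u\prec c$ at $z$ if $y\le c$ or $u$ is $k$-minus at $z$.

For a function $\psi$, the relation $u\prec\psi$ at $z$ means $u\prec\psi(x)$ at $z$. The mirror notions are *$k$-plus* and $\psi\prec u$.

Thus $u\prec\psi$ says that $u$ is in the minus phase above the graph of $\psi$. The following facts are immediate.

- The relation is monotone in $u$ and $c$, and it involves $u$ only on $B(z,b_k/2)$.
- For $c=-\infty$ it means that $u$ is minus at $z$.
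- If $[\psi]_\beta\le\varepsilon$, the relation at level $k$ implies the relation at level $k+1$ with $\psi+w_{k+1}$ in place of $\psi$. Also $\psi-w\prec U(\psi-y)\prec\psi+w$.
- No function is both minus and plus at a point. Consequently, on a vertical segment extending beyond both heights,

$$c\prec u\prec c'\quad\text{implies}\quad c\le c'+w. \tag{3.1}$$

Let $V_u=-c_0$ where $u\le u_-+c_0$, and $V_u=\Lambda$ everywhere else. On $\{u>u'\}$ it bounds the potential in the equation for $u-u'$.

DEFINITION 2. A cell is *good at level $k$* if the following hold for every $(t,z)$ in it. The unit time increments of $\varepsilon W$ are bounded by $\ell_k$ in $C^2$ on $[t,t+2\tau]\times B(z,2b)$. Moreover, for all solutions $u,u'$ on this cylinder, all frames, all $c\in[-\infty,\infty]$ and all $t'\in[t+\tau,t+2\tau]$:

(L1) If $u(t)\prec c$ on $B(z,b)$, then $u(t')\prec c+w$ at $z$.

(L2) If also $c+3w\prec u'(t)$ on $B(z,b)$, then $u(t',z)\le u'(t',z)+\eta$.

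(L3) If $u(t)$ is minus on $B(z,b)$, then the solution of $\partial_tF=\Delta F+V_uF$, $F(t)=1$, satisfies $F(t',z)\le\eta^2$.

Other cells are *defects*. Level $k$ is *established* if each cell is a defect with probability at most $\ell_k^{-M}$.

By comparison, (L2) remains true when $u'$ has a nonnegative control. Goodness depends only on the noise near the cell. Indeed, if an event implies a statement about solutions in a cylinder, then so does the event that its conditional probability, given the noise in the cylinder, is positive.

Let $u^\psi$ be the solution started from $U(\psi(x)-y)$. For parameters $(v,D,\mu)$ put

$$P_{t,t'}\psi(x)=S_{t'-t}\psi(x)+v(t'-t)+\mu Z_{t,t'}(x,\psi(x)),$$
$$e_L(t)=\lambda\omega\max\{t/L^2,\ (t/L^2)^{s/4},\ \lambda\}.$$

DEFINITION 3. Property $G(L)$ holds at level $k$, with parameters $(v,D,\mu)$, if for every $L$-admissible $\psi$ and every ball of radius $L^5$, with probability at least $3/4$,

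$$P_{0,t}\psi-2e_L(t)\prec u^\psi(t)\prec P_{0,t}\psi+2e_L(t)\quad\text{on the ball, for }\tau_k\le t\le L^2 .$$

The scale $L$ is *balanced* if $|v|L^2\le\lambda^{1/2}\omega$.

We always prove $G(L)$ with $L^6$, $9/10$ and $e_L$ in place of $L^5$, $3/4$ and $2e_L$. It then also holds at the next level if $L\ge\ell_{k+1}$.

3.3. *The induction.* Let $\mu_0=(u_+-u_-)/\int U'^2$, and define $h_0\le\varepsilon$ by $\mu_0h_0L_0^2=2L_0^{-\alpha/2}\omega_{L_0}$. From now on $|h|\le h_0$.

THEOREM 2. *Level $0$ is established, and $G(L_j)$ holds at level $0$ with parameters $(\mu_0h,1,\mu_0)$ whenever $L_j\le\ell_0^3$.*

THEOREM 3. *Suppose level $k$ is established and, for $\ell_k\le L_j\le r_k$, $G(L_j)$ holds at level $k$ and $L_j$ is balanced. Then level $k+1$ is established. Moreover, given $(t,z)$, the following holds outside an event of probability $\ell_k^{-M/2}$. Every solution that is $(k+1)$-minus on $B(z,b_{k+1})$ at time $t$ is $k$-minus on $B(z,b_{k+1}/3)$ during $[t+\tau_{k+1},t+2\tau_{k+1}]$.*

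In the next two theorems, $L=L_j$ satisfies $\ell_k^2\le L<\ell_{k+1}^2$. We assume that the levels up to $k$ are established and that each $L_i\le L$ is balanced. We also assume that $G(L_i)$ holds at every level $k'$ with $\ell_{k'}\le L_i<\ell_{k'+1}^2$.

THEOREM 4. *Let $[\psi]_\beta\le N$, where $K^{-\gamma}N_L\le N\le K^{-\gamma/2}N_L$, and fix a ball of radius $L^{10}$. Outside an event of probability $L^{-M'/(4B)}$, for each $t\in[\ell_k^2,2K^2L^2]$ there is a function $H_t$, determined by $u^\psi(t)$, such that $[H_t]_\beta\le K^{\gamma/50}N$ and*

$$H_t-w'\prec u^\psi(t)\prec H_t+w'\quad\text{on the ball.}$$

*Here $w'=\varepsilon L^{0.9\beta}$ is negligible.*

THEOREM 5. *Property $G(L_{j+1})$ holds at level $k$, with parameters that satisfy*

$$|v_{j+1}-v_j|L^2/\omega+|D_{j+1}-D_j|+|\mu_{j+1}-\mu_j|\le A^C\lambda. \tag{3.2}$$

By (3.2), $D_j$ and $\mu_j$ stay close to $1$ and $\mu_0$. The following lemma, proved in Section 4, removes the failure probability $1/4$ and extends $G(L)$ to all solutions.

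LEMMA 3. *Suppose level $k$ is established, $\ell_k\le L\le\ell_{k+1}^3$, and $G(L)$ holds at level $k$ with $|v|L^2\le K^2\omega$. Fix $t$, a ball $\mathbf B$ of radius at most $L^4$, a function $\psi$ with $[\psi]_\beta\le N_L/2$, and $J\in[A,\lambda^{-1/4}]$.*

*On the Gaussian event, and outside an event of probability $e^{-J}$, the following holds for all $t'\in[t+\tau,t+10K^2L^2]$, all open sets $O$ and all solutions $u$ in $\mathbf B$. Suppose that $[t,t']\times\mathbf B$ contains no defect, that $u(t)\prec\psi$ on $O\cap\mathbf B$, and that $u$ is minus within $2b$ of $\partial O$ at time $t$ and during $[t+\tau,t']$. Then*

$$u(t')\prec P_{t,t'}\psi+CJe_L(t'-t)$$

*at all points of $O\cap\mathbf B$ at distance at least $L^{2.2}$ from $\partial\mathbf B$.*

When $O$ is not mentioned, it is $\mathbb R^d$.

PROOF OF THEOREM 1. *Step 1: choice of $h$.* By Theorems 2, 3 and 5, the induction continues until a first unbalanced scale $L_j$ is reached, if there is one. In that case say that $h$ *exits* at $j$, with the sign of $v_j$. The fields $\pm h_0$ exit at $0$ with opposite signs.

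Let $\mathfrak h_i(h)$ be the expectation of

$$\inf\{c:\ u^0(L_i^2)\prec c\text{ on }\{0\}\times[-L_i,L_i]\},$$

truncated to $[-L_i,L_i]$. The level $k$ used here is given by $\ell_k\le L_i<\ell_{k+1}$. Up to and including the exit, Lemma 3 and (3.1) give

$$\mathfrak h_i(h)=v_iL_i^2+O(A\lambda\omega), \tag{3.3}$$

where $A,\lambda,\omega$ refer to $L_i$.

If $|h-h'|\le\eta_k$, then Lemma 1 and finite speed place the solution for $h'$ between the solutions for $h$ with controls $\pm2\eta_k^{1/2}$ on a large ball. By Lemma 2(1), $\mathfrak h_i(h)-\mathfrak h_i(h')$ is negligible.

Suppose $h$ exits at $j$ with sign $+$, and $h'$ exits at $j'$ with sign $-$. Let $i=\min\{j,j'\}$. Summing (3.2) gives $v_i(h)L_i^2\ge-A^C\lambda\omega$ and $v_i(h')L_i^2\le A^C\lambda\omega$. One of these two numbers exceeds $\lambda^{1/2}\omega$ in absolute value, with the sign of its exit. By (3.3), $\mathfrak h_i(h)-\mathfrak h_i(h')$ is not negligible.

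Since $i\le j$, the field $h$ has a neighborhood containing no field that exits with the opposite sign. The same is true of $h'$. The interval $[-h_0,h_0]$ is connected, so some $h_c$ never exits.

If $f$ is odd and $h=0$, the symmetry $u(x,y)\mapsto-u(x,-y)$ shows that (3.3) also holds with $-v_i$. Hence $h=0$ never exits.

*Step 2: the two phases.* For $h=h_c$ all levels are established. Start from $u\equiv u_-$, which is minus at every level. Let $t$ be large, and choose $k$ with $3\tau_k\le t<3\tau_{k+1}$.

Iterating (L1) shows that $u$ is $k$-minus on $B(0,2b_k)$ at time $t-\sum_{i\le k}\tau_i$, outside an event of probability $\ell_k^{-M/2}$. Apply the last statement of Theorem 3 at levels $k-1,\dots,0$, and then (L1) at level $0$. This gives

$$\mathbb P\{u(t,0)>u_-+\zeta\}\le C\sum_{i\ge0}\ell_i^{-M/2},$$

and the right side tends to $0$ with $\varepsilon$.

Now start from the constant $-R$ at time $-T$. Let $R\to\infty$ and then $T\to\infty$. Both limits are monotone. By (2.1) and interior estimates, the result is a stationary solution with a Euclidean invariant law $\nu^-_\varepsilon$. It lies below the solution started from $u_-$, so it satisfies the bound above.

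By (L1) with $c=+\infty$ in its mirror form, or directly from (2.1) and the stability of $u_-$, it is at least $u_--\zeta$ at the origin with probability tending to $1$ (see the Appendix). Since $\zeta\le\sqrt\varepsilon$, this proves the claim for $\nu^-_\varepsilon$. The measure $\nu^+_\varepsilon$ is constructed in the same way. □

**4. Erosion of droplets.**

PROOF OF LEMMA 3. Put $t_0=t$ and $\psi_0=\psi$. Given $(t_i,\psi_i)$, start $\bar u_i$ at time $t_i$ from $U(\psi_i+6w-y)$. Give it the control $\eta^{1/2}$ on $\mathbf B$, cut off smoothly outside.

Let $t_{i+1}$ be the first of the times $t_i+2\tau,t_i+3\tau,\dots$ at which $\bar u_i$ violates the upper bound of $G(L)$ in $\mathbf B$. If there is no violation, let it be the last such time before $t_i+L^2$. Let $\psi_{i+1}$ be the smallest $L$-admissible function that lies above

$$P_{t,t_{i+1}}\psi+C(i+1)e_L(\min\{t_{i+1}-t,L^2\}) \tag{4.1}$$

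on the projection of $\mathbf B$. These objects do not depend on $u$.

By Lemma 2(1), each violation has conditional probability at most $1/3$. So, outside an event of probability $e^{-J}$, there are never $J$ consecutive violations. Then $i\le CJ(1+(t_i-t)/L^2)$.

On the Gaussian event, the increments of $Z$ in $x$ are at most $N_L|x-x'|^\beta/C$ once $|x-x'|\ge L^{0.6}$, up to a negligible error caused by their dependence on $y$. Hence $\psi_{i+1}$ exceeds (4.1) by a negligible amount. For the same reason $P_{t_i,t'}P_{t,t_i}\psi-P_{t,t'}\psi$ is negligible.

Suppose $u(t_i)\prec\psi_i$. By (L2), $u\le\bar u_i+\eta$ on $O$ at time $t_i+\tau$. By (L2) with $c=-\infty$, the same holds on $\partial O$ at all later times. Lemma 1 and finite speed give $u\le\bar u_i$ from time $t_i+2\tau$ on, away from $\partial O$ and $\partial\mathbf B$. Near $\partial O$ the function $u$ is minus by hypothesis.

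Thus $u$ obeys the upper bound of $G(L)$ at the grid times in $[t_i+2\tau,t_{i+1})$. By (L1) it obeys it at the remaining times, including $t_{i+1}$, with a negligible loss. Hence $u(t_{i+1})\prec\psi_{i+1}$, and the claim follows by induction. The total margin lost near $\partial\mathbf B$ is less than $L^{2.2}$. □

COROLLARY 1. *In Lemma 3, let $L$ be balanced and $L\le\ell\le KL$. Fix a space-time region of size $\ell^{20}$. Outside an event of probability $\exp(-\ell^c)$, the following holds simultaneously for all points, times and frames in the region, and all $\psi$ with $[\psi]_\beta\le\varepsilon\ell^{-\gamma}/\log\ell$. If the hypotheses of Lemma 3 hold on $B(z,\ell^{2.3})$, $z\in O$ and $\tau\le t'-t\le10\ell^2$, then*

$$u(t')\prec S_{t'-t}\psi+\omega_\ell\ell^{\gamma/10}\quad\text{at }z.$$

PROOF. There is a family of $\exp(A^{C})$ functions with the same Hölder bound such that, up to an additive constant, every $\psi$ has a majorant in the family within $\omega_\ell$ of it on $B(x,A\ell)$. Heights, centers and frames can be restricted to nets of polynomial size. By (L1), so can the initial times. Apply Lemma 3 with $J=A^{C+1}$ and take a union bound. The terms $v(t'-t)$ and $Je_L(t'-t)$ are $o(\omega_\ell)$, and the Gaussian event bounds $Z$. □

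PROOF OF THEOREM 3. Write $r=r_k$, and note that $\omega_r\ge b_k^2$. Work in $[t,t+2\tau_{k+1}]\times B(z,2b_{k+1})$.

By Lemma 2(3), the probability of $n$ level $k$ defects that are pairwise separated, by $4\tau_k$ in time or by $b_k^2$ in space, is at most $r^{Cn}\ell_k^{-Mn/2}\le\ell_{k+1}^{-M}/2$. So we may assume that the defects lie in fewer than $n$ cylinders of radius $b_k^2$ and duration $8\tau_k$. We may also assume the event of Corollary 1 at scale $r$, and the noise bound of Definition 2.

Let $u(t)$ be $(k+1)$-minus on $B(z,b_{k+1})$. The set $\mathcal D$ where $u$ is not $k$-minus is then covered by $Cn$ balls of radius $r\log r$. We follow such a cover in time. At each step we discard a boundary layer of width $r^{2.4}$, together with any ball that meets it. The total width discarded is much less than $r^{12}$.

Two balls within distance $3r$ of each other are merged. This adds at most $2r$ to the sum of the radii.

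Suppose that the balls are separated, that their radii are at most $r\log^2r$, and that no defect occurs. Take one of them, $B(0,R)$, and let $O=B(0,R+r)$. Put $N=\varepsilon r^{-5\gamma/4}$. In every frame the ball lies below the graph of

$$\psi(x)=R-Nr^\beta\min\{|x/r|^2,1\}.$$

So $u\prec\psi+b_k$ on $O$. As long as $u$ is minus near $\partial O$, Corollary 1 keeps $\mathcal D\cap O$ within $r/4$ of the ball. Then (L1), applied to all the balls together, keeps $u$ minus near $\partial O$ for a further time $\tau_k$. The corollary therefore applies for the full time $r^2$.

Now $S_{r^2}\psi(0)\le R-cNr^\beta$, and $Nr^\beta=\omega_rr^{3\gamma/4}$ dominates both the error in the corollary and $b_k$. Using all frames, we find that the radius decreases by at least $1$.

When a defect cylinder is met, we interrupt this step and cross the cylinder using (L1) at the good cells. This creates one new ball and adds at most $Cnr$ to the sum of the radii.

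It follows that the total time during which $\mathcal D$ is nonempty or a defect is present is at most $r^4$. In particular $\mathcal D$ is empty at some time before $t+r^6$. From then on it is covered by at most $n$ balls of total radius $Cn^2r\le r\log r$. This proves (L1) at level $k+1$ for $c=-\infty$. The general case follows because $w_{k+1}>b_{k+1}$. If there are no defects, $\mathcal D$ remains empty, which is the last statement of the theorem.

For (L3), use the Feynman–Kac formula. The exceptional times contribute a factor at most $e^{C\Lambda r^4}$. The other times contain at least $r^5$ steps, each contributing at most $\eta_k^2$. Paths that travel a distance $r^{12}$ contribute at most $\exp(Cr^6-cr^{18})$. This proves (L3).

Finally, under the hypotheses of (L2), either $u$ is minus or $u'$ is plus on $B(z,b_{k+1})$. So (L2) follows from (L3) and (2.1). □

**5. Thinness of the interface.** The width of the interface must be controlled separately, since a defect may create several parallel fronts. We show that a thin part of the interface invades a thick part.

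DEFINITION 4. A function $u$ is *$(\ell,N)$-flat* at $z=(x,y)$ if, for some $c$ with $|c-y|\le\ell^2$,

$$c-N(\ell+|\cdot-x|)^\beta\prec u\prec c+N(\ell+|\cdot-x|)^\beta\quad\text{on }B(z,\ell^3).$$

We call these two functions *cones*. By (3.1), cones with overlapping windows have consistent heights. In each argument below a single interface is followed, so we suppress $y$ and say "flat over $x$."

LEMMA 4. *There is $C_0$ such that, for every $R_0$ and all small dyadic $\kappa$, the following holds. Suppose Corollary 1 applies at scale $\ell$ with no defects, and $\varepsilon\ell^{-1.6\gamma}\le N\le\varepsilon\ell^{-\gamma}/\log^2\ell$. Suppose that:*

1. *$u(t-\ell^2)$ is $(\ell,N)$-flat over $x$;*
2. *for some $\ell'\in[\kappa^2\ell,\kappa\ell]$, during $[t-\ell^2,t-\kappa^2\ell^2]$, $u$ is $(\ell',\kappa^{-\beta/2}N)$-flat over every point of a ball $\mathcal B$ of radius $\ell/\kappa$ within distance $\kappa\ell$ of $x$.*

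*Then $u(t)$ is $(\ell'',C_0N)$-flat over $x$ for all $\ell''\in[\ell/R_0,\ell/2]$.*

PROOF. Rescale so that $\ell=N=1$ and $t=x=c=0$. The error in Corollary 1 becomes $o(1)$ as $\varepsilon\to0$.

Define $\psi^+$ on the time grid of mesh $\kappa^2$, starting from $(1+|x|)^\beta$ at time $-1$. At each step apply $S_{\kappa^2}$, add the error, and take the minimum with the upper cones over $\mathcal B$. No cones are used at the last step. Define $\psi^-$ in the mirror way.

These functions have Hölder constants at most $\kappa^{-\beta/2}$. So Corollary 1 gives $\psi^-\prec u\prec\psi^+$ on a window whose radius, in the original units, exceeds $\ell^{2.8}$. By (3.1), $\psi^-\le\psi^++o(1)$ there. The exterior of the window contributes $o(1)$ to all heat averages below.

The gap $\psi^+-\psi^-$ is a subsolution of the discrete time heat equation, up to $o(1)$. It is at most $2\kappa^{\beta/2}$ on $\mathcal B$. As $\kappa\to0$, the ball $\mathcal B$ tends to contain a half-space with $0$ on its boundary. Comparison with Brownian motion killed in that half-space gives

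$$\psi^+-\psi^-\le C|x|+1/R_0\qquad\text{at times in }[-1/2,0],$$

once $\kappa$ is small.

For dyadic $r\in[1/(2R_0),1/4]$ put $\phi_r=S_{r^2}\psi^+(-r^2)$. Since $\psi^+$ is a subsolution and $\psi^-$ a supersolution, the gap bound yields

$$|\psi^\pm(0)-\phi_r|\le C(r+|x|),\qquad |\psi^+(-r^2)-S_{3r^2}\psi^+(-4r^2)|\le C(r+|x|),$$

the second for $r\le1/8$. Apply $S_{r^2}$ to the second difference. This shows that $\phi_r-\phi_{2r}$ is $O(r)$, with gradient $O(1)$, on $B(0,r)$. The gradient of $\phi_{1/4}$ is bounded near $0$. Summing over $r$, we find that $\psi^\pm(0)$ stay within $Cr\log(1/r)\le Cr^\beta$ of one constant on $B(0,r)$.

For $|x|\ge1/4$, and outside the smaller window, apply Corollary 1 to the original cones. □

We now fix further constants. If $u(t_0)$ is $(4\ell,N)$-flat over a point within $\ell$ of $x$, then Corollary 1 shows that $u$ is $(\ell,C'N)$-flat over $x$ during $[t_0+\tau,t_0+8\ell^2]$. Put $C_1=2C_0C'$ and $\iota=\theta\gamma/100$. Choose $R_0$ with $R_0^\iota\ge2C_0C_1$, and then choose $\kappa$ small. The constant $C_2$ below is produced in Lemma 6 and does not depend on $\kappa$. Set

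$$N_k^*=\varepsilon\ell_k^{-3\gamma/2},\qquad\mathfrak a_k(\ell)=C_1^{-1}N_k^*(\ell/\ell_k)^{-5\gamma/4}.$$

DEFINITION 5. Every function is *$0$-clean*. Let $\rho_k=\ell_{k+1}/(100n)$. A *seed* is a ball of radius $\rho_k$ in $\mathbb R^{d-1}$ over which $u$ is $k$-clean and, at level $k$, $(\ell,\mathfrak a_k(\ell))$-flat for all $\ell\in[\ell_k,\ell_{k+1}/4]$.

The function $u$ is *$(k+1)$-clean* over $x$ if, at level $k$, it is $(\ell_{k+1}/2,\ N^*_{k+1}\ell_{k+1}^{\gamma/10})$-flat over $x$, and $B(x,\ell_{k+1})$ contains $n$ seeds with centers at least $5\rho_k$ apart.

A cell is *$k$-fine* if the following holds for each $(t,z)$ in it and each solution on $[t,t+2\ell_k^2]\times B(z,3\ell_k^3)$. If $u(t)$ is $k$-clean and $(\ell_k,N_k^*)$-flat at $z$, then during $[t+\ell_k^2,t+2\ell_k^2]$ it is $k$-clean and $(\kappa\ell_k,C_2N_k^*)$-flat over $B(x,\ell_k)$. Flatness is here meant at level $k$.

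LEMMA 5. *Let $\mathfrak a$ be a function on $[\ell_k,\ell^\sharp]$ with $\mathfrak a_k\le\mathfrak a\le\varepsilon\ell^{-\gamma}/\log^3\ell$ and $\mathfrak a(\ell_k)=\mathfrak a_k(\ell_k)$. Assume that $\ell^\iota\mathfrak a$ is nonincreasing and $\ell^{\beta/4}\mathfrak a$ is nondecreasing. Let $\mathcal B_t=B(x_0,\rho+V(t-t_0))$, where $\rho\ge\ell^\sharp/\kappa$ and $0\le V\le\kappa/\ell^\sharp$. During $[t_0,t_1]$, suppose that:*

1. *Corollary 1 applies at level $k$, with no defects, at all scales up to $\ell^\sharp$, and the cells over $\mathcal B_t$ are $k$-fine;*
2. *over $\mathcal B_{t_0}$, $u(t_0)$ is $k$-clean and $(\ell,\mathfrak a(\ell))$-flat for all $\ell$;*
3. *over $\mathcal B_t$, for $t\ge t_0+\tau$, $u(t)$ is $(\ell,\mathfrak a(\ell))$-flat for $\ell\ge\ell^\sharp/(4R_0)$.*

*Then over $\mathcal B_t$, for $t_0+\ell_k^2\le t\le t_1$, $u(t)$ is $k$-clean and $(\ell,C_1\mathfrak a(\ell))$-flat for all $\ell$. The factor $C_1$ can be omitted if $t\ge t_0+2(\ell^\sharp)^2$.*

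PROOF. Use induction on $t$, and put $T=t-t_0$. Apply fineness from time $t-\ell_k^2$, or from $t_0$ if $T\le2\ell_k^2$. This gives cleanliness and $(\kappa\ell_k,C_2N_k^*)$-flatness over $\mathcal B_t$.

This last property, when $\kappa\ell<\ell_k$, and the induction hypothesis otherwise, verify condition 2 of Lemma 4 for any $N\ge\mathfrak a(\ell)$. Here we use $\mathfrak a(\kappa\ell)\le\kappa^{-\beta/4}\mathfrak a(\ell)$ and the smallness of $\kappa$.

Let $\ell<\ell^\sharp/(4R_0)$. There are three cases.

- If $T\le8\ell^2$, the initial flatness gives the constant $C'\mathfrak a(\ell)$.
- If $8\ell^2<T<2R_0^2\ell^2$, apply Lemma 4 at scale $\ell_1=\sqrt{T/2}$. By the first case we may take $N=2C'\mathfrak a(\ell_1)$. The result is at most $C_1\mathfrak a(\ell)$.
- If $T\ge2R_0^2\ell^2$, apply Lemma 4 at scale $R_0\ell$ with $N=2C_1\mathfrak a(R_0\ell)$. The result is at most $2C_0C_1R_0^{-\iota}\mathfrak a(\ell)\le\mathfrak a(\ell)$.

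The factors $2$ allow for the growth of $\mathcal B_t$. □

LEMMA 6. *Under the hypotheses of Theorem 4, for each $k'\le k$ a cell fails to be $k'$-fine with probability at most $\ell_{k'}^{-M'}$.*

PROOF. Level $0$ is treated in the Appendix. We pass from a level $i$ to $i+1$, and write $\ell=\ell_{i+1}$, $N=N^*_{i+1}$ and $\rho=\rho_i$.

We may assume that there are no level $i$ defects in the relevant cylinder, and that Corollary 1 and the last statement of Theorem 3 apply throughout it. By Lemma 2(3), we may also assume that the cells which are not $i$-fine lie in fewer than $n$ cylinders of radius $\ell_i^4$ and duration $8\ell_i^2$. The excluded probability is at most

$$\ell^C\ell_i^{-M/2}+\ell^{Cn}\ell_i^{-M'n/2}\le\ell^{-M'}.$$

Let $u(t)$ be $(i+1)$-clean and $(\ell,N)$-flat over $x$. All flatness below is at level $i$.

Propagate the cones in the definition of cleanliness by Corollary 1. Since $N\ell^{\gamma/10}=o(\mathfrak a_i(\ell))$, the function $u$ is $(\ell'',\mathfrak a_i(\ell''))$-flat over $B(x,C\ell)$ for $c\ell\le\ell''\le\ell/4$ and all times under consideration. This holds for any fixed $c$ and $C$. So Lemma 5 is available with $\mathfrak a=\mathfrak a_i$ and $\ell^\sharp$ a small multiple of $\ell$.

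Let $R$ be a large constant, depending on $\kappa$. We use Lemma 5 three times.

First, one of the $n$ seeds has a double that misses the projections of all the exceptional cylinders. It persists, by Lemma 5 with $V=0$.

Second, $[t+\ell^2/4,t+\ell^2/2]$ contains an interval of length $\ell^2/(8n)$ that meets no exceptional cylinder. During it, let the seed grow at speed $V=CRn/\ell$. At its end $t_1$, the properties required of a seed hold over all of $B(x,R\ell)$.

Third, every ball of radius $\rho$ in $B(x,3\ell)$ whose double misses the exceptional projections is therefore a seed during $[t+\ell^2,t+2\ell^2]$. This supplies $n$ separated seeds near each point of $B(x,\ell)$.

Next use the hypothesis of $(\ell,N)$-flatness. Theorem 3 converts it to level $i$ after the time $\tau_{i+1}$, with a loss $O(w_{i+1})$. Corollary 1 then keeps $u$ between cones of constant $CN$. Together with the seeds, this gives $(i+1)$-cleanliness.

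At time $t_1$, let $\psi^+$ be the minimum of that upper cone and the upper cones of scale $\ell^{0.99}$ over $B(x,R\ell)$. Define $\psi^-$ likewise. Their Hölder constants are at most $\varepsilon\ell^{-1.2\gamma}$, and $\psi^+-\psi^-=o(N\ell^\beta)$ on $B(x,R\ell)$.

Apply Corollary 1 from time $t_1$. After a time at least $\ell^2/2$, on $B(x,3\ell)$, the gap between the barriers is at most $\kappa N\ell^\beta$ if $R$ is large. Their gradients there are at most $CN\ell^{\beta-1}$, with $C$ independent of $\kappa$. Combined with the cones at larger distances, this gives $(\kappa\ell,C_2N)$-flatness. That passes to level $i+1$ with a loss $w_{i+1}$. □

PROOF OF THEOREM 4. The datum $U(\psi-y)$ is $k$-clean everywhere, by induction on the level, because $N\le\varepsilon\ell_k^{-2\gamma}$. Apply Lemma 5 on a ball of radius $L^{11}$, with $V=0$, $\ell^\sharp=L$ and

$$\mathfrak a(\ell)=\max\{\mathfrak a_k(\ell),\ N(\log L)(L/\ell)^\iota\}.$$

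Condition 1 fails with probability at most $L^C\ell_k^{-M'}$. Condition 3 follows from Lemma 3 with $J=A$ and the Gaussian event, since $NL^\beta\ge A^{0.9}\omega$.

At the scale $L^{0.9}$ we obtain cones of constant at most $K^{\gamma/50}N$ over every point. Let $H_t$ be their upper envelope, that is, the infimum of the upper cones. Lemma 3 covers the heights outside their windows. □

**6. Renormalization.** This section proves Theorem 5. We measure distances in units of $L$, times in units of $L^2$ and interface heights in units of $\omega$. We normalize $W$ so that $Z=\int SW(dt)$. The notation $X\lesssim Y$ means $|X|\le A^CY$, and $O(\cdot)$ allows the same factor. Put $\rho=A^2$.

The exceptional events of Theorem 4 and Lemma 3 (with $J=A$) have probabilities smaller than any fixed power of $1/L$ that we need. We discard them, and truncate each variable at the bound that it satisfies outside them. Within distance $K^3$ of the origin, replacing the plane of integration in $Z$ by $y=0$ causes a negligible error.

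Call $\psi$ *tame* if $[\psi]_\beta\le K^{-2\gamma/3}A$. Initial graphs will have constant at most $K^{-0.9\gamma}A$, and Theorem 4 is applied at most three times in succession. So all heights $H_t$ below are tame, even after an affine approximation has been subtracted.

Lemma 3 gives

$$H_{t+t'}-P_{t,t+t'}H_t\lesssim\lambda\max\{t',\ t'^{s/4},\ \lambda\}. \tag{6.1}$$

The height is also a Markov process, up to an error $O(\lambda^5)$ in $L^2$ at each point. To see this, consider the true solution after time $t$ and the solution restarted from $U(H_t-y)$. By (L2) and Lemma 1, both lie between the solutions restarted from $H_t\pm Cw'$ with controls $\pm\eta^{1/2}$. By translation invariance and Lemma 2(1), the mean heights of these two solutions differ by a negligible amount. Now use (6.1) to pass from $L^1$ to $L^2$.

6.1. *Two properties of the error.* For tame $\psi$ with $\psi(0)=0$, let $X_t(\psi)=H_t(0)-P_{0,t}\psi(0)$ be the error for the solution $u^\psi$.

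LEMMA 7. *Let $\psi^1,\psi^2$ be tame and vanish at $0$, in frames that differ by a rotation of angle $\lesssim\omega/L$. Suppose that their graphs are within height $\lambda^{1+\delta}$ of each other in $B(0,\rho)$. Let $W^1,W^2$ be copies of the noise that agree in this ball. Then, for $t=1,2$, the corresponding errors satisfy*

$$\|X^1_t-X^2_t\|_2\lesssim\lambda^{1+\min\{\delta,s/8\}/2}.$$

PROOF. The rotation moves the relevant points horizontally by $O((\omega/L)^2)$, which changes heights by a negligible amount. By Lemma 2(4) and the decay of the heat kernel, the two graphs $P_{0,t}\psi^i$ are within $O(\lambda^{1+\delta})$ of each other in $B(0,3\rho/4)$.

Let $\chi\ge0$ be a radial cutoff that equals $1$ for $\rho/4\le|z|\le3\rho/4$ and is supported in $\rho/8\le|z|\le7\rho/8$. Put $\Delta=A^C\lambda^{1+\min\{\delta,s/8\}}$. Let $u^\pm$ start from the graphs $\psi^2\pm\Delta$ and use the noise $W^2$. Give them the controls $\pm A^C\lambda^{1/2}\chi$, together with the controls $\pm\eta^{1/2}$ required by Lemma 1.

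These controls have norm $\lesssim\lambda^{1/2}$. So (6.1) and Theorem 4 hold for $u^\pm$ with the shifted noises.

Near the sphere $|z|=\rho/2$, the linear prediction for $u^+$ exceeds that for $u^1$ by at least $\Delta/2+cA^C\lambda^{1/2}t$. This dominates the errors in (6.1): the first term does so for $t\le\lambda^{1/2}$, and the second for larger $t$. By (L2), $u^1\le u^++\eta$ on that sphere at all times after the first step of length $\tau$, and inside it at the end of that step. Lemma 1 gives $u^1\le u^+$ inside. Likewise $u^1\ge u^-$. The solution $u^2$ also lies between $u^-$ and $u^+$.

The controls have a negligible effect on the linear prediction at the origin. They change the mean of an error of size $\lesssim\lambda$ by $\lesssim\lambda^{3/2}$. Hence

$$\mathbb E|X^1_t-X^2_t|\lesssim\mathbb E[H^+_t(0)-H^-_t(0)]+\Delta\lesssim\Delta .$$

Since $X^i_t\lesssim\lambda$, the claim follows. □

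Take $W^2$ to be conditionally independent of $W^1$, given the noise in the ball. Lemma 7 then shows that $X_t(\psi)$ is within $\lambda^{1+c}$ in $L^2$ of a functional of that noise.

Let $\mathsf m(\psi)=\mathbb EX_1(\psi)$. Let $\mathsf r(\psi)\in L^2(0,1)$ be the response of the local version of $X_2(\psi)$, restricted to the first unit of time. Both are $\lesssim\lambda$. By Lemma 7 and isotropy, they change by $O(\lambda^{1+c})$ if $\psi$ is altered outside $B(0,\rho)$, perturbed by $\lambda^{1+\delta}$, or changed by an affine function of slope $\lesssim1$.

We now modify $\Phi\in\{\mathsf m,\mathsf r\}$ so that two of these invariances are exact. Given a continuous $g$ on $B(0,\rho)$, subtract its affine $L^2$ projection. Take the largest tame function below the result on that ball, normalize it to vanish at $0$, and evaluate $\Phi$ there. On our graphs this changes $\Phi$ by $O(\lambda^{1+c})$.

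The modified $\Phi$ is bounded by $A^C\lambda$ and depends only on $g|_{B(0,\rho)}$ modulo affine functions. It retains the continuity property above, and $\mathsf m$ is invariant under orthogonal maps of $x$. We write $\Phi(g;x)$ for $\Phi(g(x+\cdot))$, and $\mathbb E_i$ for conditional expectation given the noise up to time $i$.

LEMMA 8. *There are $\delta,c>0$ with the following property. For integers $i<j\le K^2+2$, and conditionally on the past at time $i$, the functions $H_j$ and $P_{i,j}H_i$ can be coupled so that they differ by at most $\lambda^{1+\delta}$ on $B(0,K^2)$ with probability $1-\lambda^c$.*

PROOF. Let $t_0=\lambda^{c_1}$, with $c_1$ small. Let $E$ be $H_{j-t_0}-P_{i,j-t_0}H_i$, cut off outside $B(0,2K^2)$. By (6.1), $E\lesssim\lambda K^2$ and

$$H_j=P_{i,j}H_i+S_{t_0}E+O(\lambda t_0^{s/4})\quad\text{on }B(0,K^2).$$

The term $S_{t_0}E$ is exactly the change in $P_{i,j}H_i$ produced by the control $2(\mu t_0)^{-1}S_{t-j+t_0}E$ acting during $[j-t_0/2,j]$, with a cutoff in $y$. This control is adapted, and its norm is $\lesssim\lambda K^Ct_0^{-C}\le\lambda^{1/2}$. Apply Lemma 2(1). □

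6.2. *The new parameters.* Put $\Phi_q(g)=\mathbb E\Phi(g+\mu Z_{0,q})$ for integers $1\le q\le q_*=\lfloor K^2\rfloor+2$. Let $\|g\|_*$ be a $C^l$ norm on $B(0,2\rho)$ modulo affine functions, with $l$ large and fixed.

Adding $g$ on $B(0,\rho)$ amounts to a control of norm $\lesssim\|g\|_*$ in the last unit of time. Expanding the Cameron–Martin density gives

$$\Phi_q(g)=\Phi_q(0)+\Phi_q'(g)+O(\lambda\|g\|_*^2),\qquad \Phi'_q(g)\lesssim\lambda\|g\|_*,$$

with $\Phi_q'$ linear.

In law, $Z_{0,q_*}=Z_{0,q}+S_qZ'$, where $Z'$ is independent and centered. Also $\mathbb E\|S_qZ'\|_*^2\lesssim\int_q^\infty t^{-2-a/2}dt\lesssim q^{s-2}$. Therefore

$$\Phi_q(g)=\Phi_{q_*}(0)+\Phi_{q_*}'(g)+O\big(\lambda(\|g\|_*^2+q^{s-2})\big). \tag{6.2}$$

By orthogonal invariance, $\mathsf m'_{q_*}$ vanishes on odd polynomials, and on quadratic polynomials it equals $\bar D\Delta g(0)$ for some $\bar D\lesssim\lambda$. Define

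$$v'=v+\mathsf m_{q_*}(0),\qquad D'=D+\bar D,\qquad \bar{\mathsf r}=\mathsf r_{q_*}(0),\qquad\mu'=\mu+\int_0^1\bar{\mathsf r}\,dt .$$

These parameters satisfy (3.2). Let $S'$ correspond to $D'$. Let $P'$ have parameters $(v',D',\mu)$, and $P''$ parameters $(v',D',\mu')$.

Put

$$F_q(g)=\mathsf m_q(g)-\mathsf m_{q_*}(0)-(S_1'-S_1)g(0).$$

For $g=S_qH$ with $H$ tame, we have $\|g\|_*^2\lesssim q^{s-2}$, and the derivatives of $g$ of order at least four are $\lesssim q^{(s-4)/2}\le q^{s-2}$. The constant and Laplacian terms in (6.2) cancel, so

$$F_q(S_qH)\lesssim\lambda q^{s-2}=\lambda q^{-1-a/2}. \tag{6.3}$$

Let $X_j'=H_{j+1}-P'_{j,j+1}H_j$. The Markov property, Lemma 8 and (6.1) give, for $q=j-i\ge1$,

$$\mathbb E_iX'_j(x)=F_q(S_qH_i;x)+O(\lambda^{1+c})\quad\text{in }L^2. \tag{6.4}$$

Errors of size $\lambda^{1+c}$ remain of that form when multiplied by $K^C$. We omit them from now on.

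LEMMA 9. *There is $c_2\in(0,s/4)$, depending only on $a$ and $d$, such that if $[\psi]_\beta\le K^{-0.9\gamma}A$, then*

$$\|H_T(x)-P''_{0,T}\psi(x)\|_2\lesssim\lambda T^{s/2-c_2},\qquad1\le T\le K^2.$$

PROOF. First let $T$ be an integer. Then

$$\mathcal E:=H_T-P'_{0,T}\psi=\sum_{j<T}S'_{T-1-j}X'_j .$$

By (6.3) and (6.4), $\mathbb E\mathcal E\lesssim\lambda$. We estimate the martingale increments $(\mathbb E_{i+1}-\mathbb E_i)\mathcal E$. Put $\nu=T-i$, and let $p_\nu$ be the kernel of $S'_\nu$. Since $a'<d-1$,

$$\iint p_\nu(x)p_\nu(x')\min\{1,(r/|x-x'|)^{a'}\}\,dx\,dx'\le C(r/\sqrt\nu)^{a'}. \tag{6.5}$$

*The terms $j=i+q$ with $q\ge2$.* By (6.4), these are centered versions of $F_{q-1}(S_{q-1}H_{i+1};x)$. This expression is Lipschitz in $H_{i+1}$ with constant $\lesssim\lambda$. So we may replace $H_{i+1}$ by $P_{i,i+1}H_i$, at a cost $O(\lambda^2)$.

Given the past, the result has size $\lesssim\lambda q^{-1-a/2}$. Up to heat kernel tails, it depends on the noise within distance $C\rho\sqrt q$ of $x$. Its response is zero, because $F_{q-1}$ does not change when a constant is added. By Lemma 2(2) and (6.5), the total $L^2$ norm of these terms is

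$$\lesssim\lambda\sum_{q\le\nu/2}q^{-1-a/2}(q/\nu)^{a'/4}+\lambda\sum_{q>\nu/2}q^{-1-a/2}\lesssim\lambda\nu^{-a'/4}.$$

Here we used $a'<2a$.

*The terms $j=i,i+1$.* For $\nu\ge3$ they sum to $S'_{\nu-2}Y_i$, where

$$Y_i=(\mathbb E_{i+1}-\mathbb E_i)(H_{i+2}-P'_{i,i+2}H_i).$$

The remaining values of $\nu$ contribute $\lesssim\lambda$. By Lemma 7, $Y_i(x)$ is a local functional of the noise, of size $\lesssim\lambda$, with response $\mathsf r(H_i;x)$. The change from $D$ to $D'$ adds a linear functional of response zero.

Subtract from $Y_i$ the term $\int_i^{i+1}\bar{\mathsf r}(t-i)S'_{i+2-t}W(dt)$, and call the difference $\tilde Y_i$. Its response is $\tilde{\mathsf r}_i(x)=\mathsf r(H_i;x)-\bar{\mathsf r}$. By Lemma 2(2) and (6.5),

$$\|S'_{\nu-2}\tilde Y_i\|_2^2\lesssim\lambda^2\nu^{-a'/2}+\iint_{|x-x'|>C\rho}p_{\nu-2}(x)p_{\nu-2}(x')\,\frac{|\mathbb E\langle\tilde{\mathsf r}_i(x),\tilde{\mathsf r}_i(x')\rangle|}{|x-x'|^a}\,dx\,dx' .$$

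For $i\ge1$, condition at time $i-q$, where $q=\min\{i,\lfloor|x-x'|\rfloor\}$. Use Lemma 8 to replace $H_i$ by $P_{i-q,i}H_{i-q}$. By (6.2), the two conditional means are $\lesssim\lambda q^{(s-2)/2}$. By Lemma 2(2), the conditional covariance is $\lesssim\lambda^2(\sqrt q/|x-x'|)^a$. Hence the expectation in the integrand is $\lesssim\lambda^2q^{-c}$. For $i=0$ it is $\lesssim\lambda^2$.

Now sum the squares of the martingale increments over $i$. Since $\sum_{\nu\le T}\nu^{-a/2}\le CT^s$, and each term gains a power of $\nu$ or of $i+1$, we obtain

$$\Big\|H_T-P'_{0,T}\psi-\int_0^T\bar{\mathsf r}(\{t\})S'_{T-t}W(dt)\Big\|_2\lesssim\lambda T^{s/2-c_2}, \tag{6.6}$$

where $\{t\}$ is the fractional part of $t$.

An incomplete step at either end contributes $\lesssim\lambda$. So (6.6) holds for real $T$. Starting the time grid at $\vartheta\in[1,2)$ shows that it also holds with $\{t-\vartheta\}$ in place of $\{t\}$. Averaging over $\vartheta$ replaces $\bar{\mathsf r}$ by its integral, which proves the lemma. □

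PROOF OF THEOREM 5. Let $\psi$ be $KL$-admissible, so that $[\psi]_\beta\le K^{-\gamma}A$. Fix $x$ and an integer $T\le K^2$, and put

$$\xi_j=S'_{T-1-j}(H_{j+1}-P''_{j,j+1}H_j)(x),\qquad\Gamma=A^C\lambda T^{s/2-c_2}.$$

Then $|\xi_j|\le\Gamma$. By the Markov property and Lemma 9 applied to $H_i$, outside the discarded events,

$$\mathbb E_i\Big|\sum_{j\ge i}\xi_j\Big|\le\Gamma\qquad\text{for every }i.$$

Call a time $i$ regular if this inequality holds. We use the John–Nirenberg argument. Starting from a regular time, the partial sums exceed $8\Gamma$ in absolute value at a later regular time with conditional probability at most $1/3$. Indeed, when they do, the full sum exceeds $4\Gamma$ with conditional probability at least $3/4$, while Markov's inequality bounds the probability of the latter event by $1/4$.

Iterating shows that the event that all times are regular and $|\sum_j\xi_j|>9A\Gamma$ has probability at most $3^{-\lfloor A\rfloor}$. Take a union bound over $T$ and over a net of points $x$ of polynomial size. Hölder continuity and (6.1) handle the other points and times. On any given ball of radius $(KL)^6$ in the original units, with probability at least $9/10$,

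$$H_t-P''_{0,t}\psi\lesssim\lambda t^{s/2-c_2},\qquad1\le t\le K^2 .$$

For $t\le1$, Lemma 3 and (3.2) give the required two-sided relation with an error $\lesssim\lambda\max\{t^{s/4},\lambda\}$.

In the present units, $e_{KL}(t)\ge\lambda K^{s/2-\alpha}\max\{t^{s/4},\lambda\}$. For $1\le t\le K^2$, the ratio of the error to $e_{KL}(t)$ is at most $A^CK^{\alpha-2c_2}<1$. For $t\le1$ it is at most $A^CK^{\alpha-s/2}<1$. This proves $G(KL)$. □

**7. Other models.** The slow decay of $Q$ is used in an essential way in Section 6. Since $a<d-1$, the long waves of $W$ dominate the short range randomness generated by the nonlinearity, and this is the source of the gain $c_2$. For rapidly decaying $Q$ the two are of the same order, and a central limit step would be needed. We do not prove coexistence in that case. Nor do we prove uniqueness of the invariant measure for $h\ne h_c$.

Isotropy enters through Lemma 7 and through the use of all frames in Section 4. It is the reason why tuning the single parameter $h$ suffices. As a by-product, at $h=h_c$ the parameters $D_j$ and $\mu_j$ converge. The interface is then described by a linear stochastic heat equation at every scale $L_j$, with relative error $O(L_j^{-\alpha})$.

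## APPENDIX

PROOF OF LEMMA 2. The squared norm of a control $\varphi$ is a constant times $\varepsilon^{-2}\iint|\hat\varphi|^2/\hat Q\,d\xi\,dt$. Part 1 follows from Girsanov's theorem and the lower bound on $\hat Q$, because $2s-2+a=0$.

For part 2, let $\pi,\pi'$ be distributions supported in the two balls, and put $|\pi|^2=\langle\pi,Q*\pi\rangle$. The lower bound on $\hat Q$ gives

$$|\pi(\phi((\cdot-z)/\rho))|\le C\rho^{a/2}\|\phi\|_{H^q}|\pi| .$$

Multiply $Q(z_1-z_2)-Q(z-z')$ by cutoffs to the two balls, and expand it in a Fourier series at scale $\rho$. The derivative bounds on $Q$ give

$$\langle\pi,Q*\pi'\rangle=Q(z-z')\pi(1)\pi'(1)+O\big((\rho/|z-z'|)^{a+1}|\pi||\pi'|\big).$$

This handles the first Wiener chaos. It also bounds the correlation between the two Gaussian spaces by $C(\rho/|z-z'|)^a$. The correlation between the $j$th chaoses is at most the $j$th power of this number, which proves part 2.

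In part 3 the pairwise correlations are at most $1/n$. So the joint covariance is at most twice its block diagonal part. Under this condition, the Gaussian Hölder inequality of [10] states that $\mathbb E\prod Y_i\le\prod\|Y_i\|_2$ for nonnegative functions $Y_i$ of the blocks. Apply it to the indicators.

For part 4, $\operatorname{Var}Z_{0,t}=\varepsilon^2\int_0^t\mathbb EQ(G_r,0)\,dr$, where $G_r$ is Gaussian in $\mathbb R^{d-1}$ with variance of order $r$. Since $a<d-1$, the integrand is at most $Cr^{-a/2}$. Differentiating the heat kernel gives the bounds for $\partial_DZ$ and for the increments. For the last bound use

$$|Q(z)-Q(z')|\le C|z-z'|^{\kappa_0}(|z|^{-a-\kappa_0}+|z'|^{-a-\kappa_0}),$$

with $\kappa_0<\min\{1,d-1-a,2-a\}$. □

PROOF OF THEOREM 2 AND OF LEMMA 6 AT LEVEL 0. Recall that $r=\ell_0^{s/10}$ and $\zeta=\varepsilon r$. On any region of polynomial size, the unit time increments of $\varepsilon W$ are at most $\varepsilon r^{1/2}$ in $C^2$, outside an event of probability $e^{-cr}$. We work on this event.

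Subtract from $u$ the solution of $d\Xi=-\Xi\,dt+\varepsilon\,dW$ that vanishes at the initial time. This turns the noise and $h$ into a forcing of size $O(\varepsilon r^{1/2})=o(\zeta)$ for bounded solutions. By (2.1) and comparison with an ordinary differential equation, every solution lies in $[u_--\zeta/2,u_++\zeta/2]$ after the time $\tau_0$, away from the boundary.

The supersolutions of Fife and McLeod [11] have the form

$$U(c+C\zeta(1+t)-y)+\zeta(1/4+e^{-c't}).$$

Together with finite speed, they give (L1) when $c-y\le b_0/2$. They also give the same bound at all intermediate times, with $2\zeta$ in place of $\zeta$. When $c-y>b_0/2$, (L1) follows from $u\le u_++\zeta/2$.

In (L2), these bounds and $w_0\gg\zeta\tau_0$ show that $u>u'$ is possible only where $u\le u_-+c_0$ or $u'\ge u_+-c_0$. There the potential is at most $-c_0$. This gives (L2), and (L3) follows in the same way.

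Next suppose that $u(0)=U(c-y)+\phi_0$ with $|\phi_0|\le\varepsilon^{0.8}$ on a ball of radius at most $\varepsilon^{-0.03}$. Let $t\le\varepsilon^{-0.01}$. By finite speed we may cut off the data and the forcing outside the ball.

The linearized semigroup is $S_te^{t\mathcal L}$, where $D=1$ and $\mathcal L=\partial_y^2+f'(U(c-y))$. On bounded uniformly continuous functions, $e^{t\mathcal L}$ converges exponentially in norm to the projection onto $U'(c-y)$ [16]. Write this projection as $U'(c-y)\Pi$, with $\Pi g=\int U'g\,dy/\int U'^2$.

In Duhamel's formula, the quadratic terms total $O(\varepsilon^{1.6}t)$. The complementary part of the stochastic convolution is $O(\varepsilon r^{1/2})$, as one sees by integrating by parts on unit time intervals. Hence, for $t\ge\tau_0$,

$$u(t)=U(\Psi_t-y)+O(\varepsilon r^{1/2}),\qquad \Psi_t=c+S_t\Pi\phi_0+\mu_0ht+\Pi Z_{0,t}. \tag{A.1}$$

In particular $\Psi_t\prec u(t)\prec\Psi_t$. By Lemma 2(4), $\Pi Z_{0,t}$ differs from $\mu_0Z_{0,t}(x,c)$ by a negligible amount.

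For $u^\psi$ we have $\Pi\phi_0=\psi-c+O(\varepsilon^{1.6})$. So (A.1) proves $G(L_j)$ for $L_j\le\ell_0^3$.

Finally, let $u$ be $(\ell_0,N_0^*)$-flat. After the time $\tau_0$, (L1) and the bound $|u-u_\pm|$ obtained above show that the hypothesis of (A.1) holds, with

$$|\Pi\phi_0|\le CN_0^*(\ell_0+|\cdot-x|)^\beta .$$

At times in $[\ell_0^2,2\ell_0^2]$, the gradient of $S_t\Pi\phi_0$ near $x$ is at most $CN_0^*\ell_0^{\beta-1}$. The other nonconstant terms of $\Psi_t$ are $o(N_0^*\ell_0^\beta)$ on the Gaussian event. This gives $(\kappa\ell_0,C_2N_0^*)$-flatness, with $C_2$ independent of $\kappa$. So the cell is $0$-fine. □
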